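# Inapproximability of Truthful Multi-Unit Auctions via Shattering of Menus

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a multi-unit auction, $m$ identical items are sold by a mechanism whose running time should be polynomial in $\log m$. Dobzinski and Nisan gave a deterministic truthful 2-approximation in 2007 and asked whether one can do better. We prove that one cannot, with no further assumption on the mechanism. Every deterministic truthful mechanism with approximation ratio $\rho<2$ needs $\Omega(m)$ bits of communication, already for two bidders with $O(\log m)$-bit values. In fact, it needs asymptotically as many bits as it takes to write down a whole valuation. For valuations given by circuits, no such mechanism runs in polynomial time unless P = NP. Our structural result is phrased in terms of the $k$-dimension of Daniely, Schapira and Shahaf. We show that any ratio below 2 forces the price menus of the mechanism to shatter a large set of quantities, and we embed a hard problem in that set.

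## 1 Introduction

A basic question in algorithmic mechanism design is how much welfare is lost when an efficient algorithm must also be truthful. Multi-unit auctions are the simplest setting in which this question arises [13]. There are $m$ identical items and $n$ bidders. Bidder $i$ has a nondecreasing valuation $v_i:\{0,\dots,m\}\to\{0,\dots,W\}$ with $v_i(0)=0$. The goal is to choose quantities $q_i$ with $\sum_i q_i\le m$ that maximize the welfare $\sum_i v_i(q_i)$. A mechanism has *ratio* $\rho$ if its welfare is always at least $\mathrm{OPT}/\rho$. It is *efficient* if it uses resources polynomial in $n$, $\log m$ and $\log W$.

Without incentives the problem has a fully polynomial approximation scheme. Truthful approximation schemes exist for single-minded bidders [2], and for general valuations if randomization is allowed [6, 18]. For deterministic truthful mechanisms the best known ratio is 2, due to Dobzinski and Nisan [7]. Whether it can be improved is the main open problem of [7], and is listed in [6] among the major open questions of the field.

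Matching lower bounds are known for three restricted classes of mechanisms:

- two-bidder mechanisms that always allocate all the items [12];
- VCG-based mechanisms [7];
- *scalable* mechanisms, whose allocation does not depend on the unit in which values are measured [8].

The last paper names the removal of scalability as its main open problem. It also exhibits truthful $(1+\epsilon)$-approximations that are not affine maximizers. Hence a general bound cannot be obtained by showing that all good mechanisms are of VCG type.

We prove the lower bound of 2 for all deterministic truthful mechanisms. Our argument resembles the two-step scheme of Daniely, Schapira and Shahaf [3], which extends the VC method of [15] to multivalued classes. One first shows that a good ratio forces a class of functions attached to the mechanism to shatter a large set. One then embeds a hard problem in that set. In [3] the scheme is applied to combinatorial auctions, and the shattered coordinates are items. Here they are quantities, and the functions are price menus.

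### 1.1 Shattering Menus and Implications for Multi-Unit Auctions

**Definition 1.1 ([3]).** A class $\mathcal H\subseteq Y^X$ *$k$-shatters* a set $R\subseteq X$ if there are $k$-element sets $Y_s\subseteq Y$, for $s\in R$, such that $\prod_{s\in R}Y_s\subseteq\mathcal H|_R$. The *$k$-dimension* of $\mathcal H$ is the largest size of such a set.

It suffices to consider two bidders, Alice with valuation $v$ and Bob with valuation $u$, since further bidders can be given the zero valuation. From now on, all mechanisms are deterministic unless stated otherwise, and logarithms are to base 2.

**Definition 1.2 (menus).** Fix a truthful mechanism and a valuation $u$. Let $\bar p_u(s)$ be Alice's least payment over all reports that win her at least $s$ items, or $\infty$ if there is no such report. Her *menu* is $p_u(s)=\bar p_u(s)-\bar p_u(0)$. For an integer $\Delta\ge1$, the class of *rounded menus*, on the domain $\{1,\dots,m-1\}$, is
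$$\mathcal H_\Delta=\Big\{\,s\mapsto\big\lfloor \min(p_u(s),W)/\Delta\big\rfloor \;:\; u\text{ a valuation}\Big\}.$$

Our main structural result is the following.

**Theorem 1.3.** *For every $\rho<2$ there is a constant $C$ such that the following holds for all $m\ge2$ and $W\ge C$. Consider a truthful two-bidder mechanism with ratio $\rho$. After possibly exchanging the names of the bidders, there is a $\Delta$ such that $\mathcal H_\Delta$ $k$-shatters $\{1,\dots,r\}$ whenever*
$$k\ge2,\qquad r\le m-1,\qquad rk\le \frac{W}{C\log W}.$$

In [3], shattering is obtained by counting, through a generalization of the Sauer–Shelah Lemma. We do not use that lemma. A ratio close to 2 does not by itself distinguish nearby prices, so at the outset there is nothing to count. We use a rigidity argument instead, which we now outline.

Suppose that each bidder cares about only two quantities: a partial one, and all $m$ items. Alice values these at $a$ and $a+z$, and Bob at $c$ and $c+x$. If the partial quantities fit together and $a\approx c$, then a ratio below 2 leaves three outcomes: Alice takes everything, Bob takes everything, or they split.

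Truthfulness makes the boundary between "split" and "Bob" a curve $x=h(a)$, and the boundary between "split" and "Alice" a curve $z=g(c)$. Where the two boundaries meet, "Alice" borders on "Bob", and that boundary depends only on the two total values. Hence the two-parameter family of points $(a+g(c),\,c+h(a))$ lies on one monotone curve. This forces $h$ and $g$ to be affine.

The argument applies at every scale, down to values of constant size, so the intercepts are negligible. Scalability on these profiles is therefore a consequence of the ratio. It follows that Bob can set Alice's prices for different quantities independently of one another, which is shattering.

### 1.2 Inapproximability Results

Table 1 places our result among the earlier ones.

| Mechanisms for general valuations | Efficient upper bound | Lower bound |
|---|---|---|
| Not necessarily truthful | $1+\epsilon$ (see [7]) | – |
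| Truthful in expectation | $1+\epsilon$ [6] | – |
| Universally truthful | $1+\epsilon$, for fixed $\epsilon$ [18] | – |
| Deterministic, two bidders, all items allocated | 2 | 2 [12] |
| Deterministic, VCG-based | 2 [7] | 2 [7] |
| Deterministic, scalable | 2 [7] | 2 [8] |
| **Deterministic, unrestricted** | 2 [7] | **2 [new]** |

*Table 1: Approximation ratios for multi-unit auctions.*

We treat both standard ways of accessing the valuations.

**Communication and value queries.** Each bidder holds a valuation, and the transcript of the protocol must determine the allocation. Payments need not be computed.

**Theorem 1.4.** *For every $\rho<2$ there is a constant $C$ such that the following holds for all $n,m\ge2$ and $W\ge C$. Consider a truthful mechanism with ratio $\rho$.*

1. *Every deterministic protocol for its allocation rule uses at least*
$$(m-1)\log\frac{W}{Cm\log W}-1$$
*bits in the worst case.*
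2. *Every bounded-error randomized protocol for its allocation rule uses $\Omega(\min\{m,W/\log W\})$ bits.*
3. *If $W\ge m^2$, or if real values are allowed, then $\Omega(m)$ value queries are needed.*

The first bound is asymptotically exact for two bidders. Alice can send her whole valuation in $\lceil\log\binom{m+W}{m}\rceil$ bits, and Bob can then announce an optimal allocation, which is truthful with VCG payments. For $W=m^\gamma$ with fixed $\gamma>1$, both bounds equal $(\gamma-1+o(1))\,m\log m$. Thus ratio 2 costs polylogarithmic communication, while any fixed smaller ratio costs as much as the exact optimum. The factor $\log m$ comes from $k$-shattering with large $k$.

**Computational complexity.** Here each valuation is given by a Boolean circuit, as in [12, 8].

**Theorem 1.5.** *Unless P = NP, no polynomial-time truthful mechanism has a constant ratio $\rho<2$ for two bidders whose valuations are given by circuits.*

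**Relation to earlier techniques.** The closest work is [8]. Our two-step valuations come from its "induced mechanisms". Theorem 2.7 is a quantitative version, without scalability, of its result that prices in a middle range are weighted VCG prices. We remove scalability from the hardness theorem of [8], but we do not give a complete characterization of the mechanisms.

Lemmas 2.2 and 2.4 are local forms of the positive association of differences in Roberts' theorem [17, 12]. The doubling step in Appendix A is the argument of Hyers [10]. Lower bounds through menus originate in [4]; see also [5]. Staircase valuations were used in [14] to prove hardness of the exact optimum.

The lower bounds in [9, 16] require the protocol itself to have dominant strategies. We require only that the allocation rule be truthful, so our bounds also cover ex-post Nash implementations.

### 1.3 Organization

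Section 2 proves Theorem 1.3. Sections 3 and 4 deduce the communication and computational bounds. Appendix A proves a lemma on approximately linear functions. Appendix B proves two standard facts about truthfulness, and Appendix C lists open questions.

## 2 Approximation vs. Shattering of Menus

Fix a truthful two-bidder mechanism with ratio $\rho<2$. Fix $\eta\in(0,\frac1{10}]$ with
$$\rho(1+4\eta)<2,$$
and let $N_0=\lceil1000/\eta^2\rceil$. Implied constants depend only on $\rho$, and $W$ is larger than a suitable such constant.

We use two standard consequences of truthfulness (see Appendix B).

- **Weak monotonicity** [1]. Suppose that a bidder replaces $v$ by $v'$, and call $v'(q)-v(q)$ the *gain* at $q$. The gain at the new quantity is at least the gain at the old quantity.
- **Taxation.** The menu $p_u$ is nondecreasing, $p_u(0)=0$, and Alice receives a quantity that maximizes $v(q)-p_u(q)$.

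### 2.1 Two-Step Valuations

For $1\le s\le m-1$, let $[s;a,z]$ be the valuation that equals $0$ below $s$, equals $a$ on $\{s,\dots,m-1\}$, and equals $a+z$ at $m$. A *type* is a pair $\pi=(s,t)$ of positive integers with $s+t\le m$. The *profile* $(a,z\mid c,x)$ of type $\pi$ gives Alice $[s;a,z]$ and Bob $[t;c,x]$. We name three outcomes:

- $\mathsf A$: Alice gets $m$ items.
- $\mathsf B$: Bob gets $m$ items.
- $\mathsf S$: Alice gets at least $s$ items and Bob gets at least $t$.

Positive integers $a,c$ are *balanced* if $\rho\max(a,c)<a+c$. This holds whenever their ratio is at most $1+4\eta$.

**Lemma 2.1.** *If $a,c$ are balanced, then the outcome at $(a,z\mid c,x)$ is $\mathsf A$, $\mathsf B$ or $\mathsf S$.*

*Proof.* Any other outcome has welfare at most $\max(a,c)$, while $\mathrm{OPT}\ge a+c$. ∎

Let $1\le a\le W/4$, and consider the profiles $(a,0\mid a,x)$ of type $\pi$. The outcome is never $\mathsf A$, whose welfare is $a<2a/\rho$. By the ratio, it is $\mathsf S$ at $x=0$ and $\mathsf B$ at $x=3a$. By weak monotonicity, $\mathsf B$ at $x$ implies $\mathsf B$ at $x+1$. So there is a threshold $h_\pi(a)$ such that the outcome is $\mathsf S$ for $x\le h_\pi(a)$ and $\mathsf B$ for larger $x$.

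Symmetrically, the outcome at $(c,z\mid c,0)$ is $\mathsf S$ for $z\le g_\pi(c)$ and $\mathsf A$ for larger $z$. Outcome $\mathsf B$ at $(a,0\mid a,x)$ requires $a+x\ge2a/\rho$, and similarly for $\mathsf A$. Therefore
$$4\eta a-1\le h_\pi(a),\,g_\pi(a)\le3a. \tag{1}$$

### 2.2 The Boundaries Between Outcomes

**Lemma 2.2.** *Suppose that $(a,z\mid c,x)$ has outcome $\mathsf B$, and that $(a',z'\mid c',x')$ has the same type and outcome $\mathsf S$. Let $c''=\max(c,c')+1$. If $a'<a$, the numbers $a',c''$ are balanced, and $c''+x'\le W$, then $x'\le x+1$.*

*Proof.* Suppose that $x'\ge x+2$. In both profiles, let Bob switch to $u''=[t;c'',x+1]$.

In the first profile his gain is $0$ below $t$, is $c''-c$ on $\{t,\dots,m-1\}$, and is $c''-c+1$ at $m$. So he keeps all $m$ items.

In the second profile his gain is $0$ below $t$, is $c''-c'\ge1$ on $\{t,\dots,m-1\}$, and is at most $c''-c'-1$ at $m$. So his quantity stays in $\{t,\dots,m-1\}$. By Lemma 2.1, the outcome is still $\mathsf S$.

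Thus, against $u''$, Alice gets a quantity in $\{s,\dots,m-1\}$ with $[s;a',z']$, and gets nothing with $[s;a,z]$. When she switches from the former to the latter, her gain is $a-a'>0$ at the old quantity and $0$ at the new one. This contradicts weak monotonicity. ∎

Call $a,c$ *close* if both lie in $[N_0/2,\,W/9]$ and their ratio is at most $1+2\eta$. In that case, any two integers within distance 2 of the set $\{a,c\}$ are balanced.

**Lemma 2.3.** *Let $a,c$ be close and let $x,z\le W/2$. For the profile $(a,z\mid c,x)$ of type $\pi$:*

1. *outcome $\mathsf B$ implies $x\ge h_\pi(a-1)-1$;*
2. *outcome $\mathsf A$ implies $z\ge g_\pi(c-1)-1$;*
3. *outcome $\mathsf S$ implies $x\le h_\pi(a+1)+2$ and $z\le g_\pi(c+1)+2$.*

*Proof.* For item 1, apply Lemma 2.2 to the given profile and to $(a-1,0\mid a-1,h_\pi(a-1))$, whose outcome is $\mathsf S$. For the first inequality of item 3, apply it to $(a+1,0\mid a+1,h_\pi(a+1)+1)$, whose outcome is $\mathsf B$, and to the given profile. The other two inequalities follow by exchanging the bidders. ∎

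The next lemma holds for arbitrary valuations. It is what links different types.

**Lemma 2.4.** *Suppose that Alice gets all the items at $(v,u)$ and Bob gets all the items at $(v',u')$. Then it is impossible that both $v'(m)\ge v(m)+2$ and $u'(m)\le u(m)-2$.*

*Proof.* Suppose that both inequalities hold. Let $v''$ and $u''$ vanish below $m$, with $v''(m)=v(m)+1$ and $u''(m)=u(m)-1$.

Start at $(v,u)$. When Alice switches to $v''$, her gain is positive only at $m$, so she keeps all the items. When Bob then switches to $u''$, his gain is $0$ at his old quantity $0$ and is negative at $m$. So Bob does not get $m$ items at $(v'',u'')$.

Now start at $(v',u')$, and let Bob switch first. The same argument shows that Alice does not get $m$ items at $(v'',u'')$. The welfare there is therefore $0$, although $\mathrm{OPT}>0$. ∎

A *window* is a set $\{N,\dots,N+\lfloor\eta N\rfloor\}$, where $N\ge N_0$ is an integer and $(1+\eta)N\le W/10$. If $a,c$ lie in a common window, then $a\pm1$ and $c\pm1$ are close. For such $a,c$, define the point
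$$P_\pi(a,c)=\big(a+g_\pi(c),\;c+h_\pi(a)\big).$$

**Lemma 2.5.** *Let $P=(P_1,P_2)$ and $P'=(P'_1,P'_2)$ be two such points, possibly from different types and windows. If $P_1'\ge P_1+9$, then $P_2'>P_2-9$.*

*Proof.* Let $P=P_\pi(a,c)$, and consider the profile
$$\big(a+1,\;g_\pi(c)+3\;\big|\;c-1,\;h_\pi(a)-2\big)$$
of type $\pi$. It is valid by (1). Item 1 of Lemma 2.3 rules out $\mathsf B$, and item 3 rules out $\mathsf S$. So the outcome is $\mathsf A$. The bidders' values for all $m$ items are $(P_1+4,\,P_2-3)$.

The symmetric construction for $P'$ gives a profile with outcome $\mathsf B$ in which these values are $(P_1'-3,\,P_2'+4)$. If $P_1'\ge P_1+9$ and $P_2'\le P_2-9$, the two profiles contradict Lemma 2.4. ∎

### 2.3 Approximate Linearity

Fix a type, and write $h=h_\pi$ and $g=g_\pi$. Let $[a,a+p]$ and $[c,c+q]$ lie in a common window, where $p,q\ge0$. Put
$$\delta_h=h(a+p)-h(a),\qquad \delta_g=g(c+q)-g(c).$$
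Then $P_\pi(a+p,c)-P_\pi(a,c+q)=(p-\delta_g,\;\delta_h-q)$. Applying Lemma 2.5 to these two points in both orders gives
$$\delta_h>q-9\quad\text{or}\quad\delta_g>p-9, \tag{2}$$
$$\delta_h<q+9\quad\text{or}\quad\delta_g<p+9. \tag{3}$$

**Lemma 2.6.** *Let $h,g$ be integer-valued functions with $0\le h(a),g(a)\le3a$ that satisfy (2) and (3) in every window. Then there are reals $\alpha,\beta$ such that, for $N_0\le a\le W/25$,*
$$h(a)=\alpha a+O(\log W),\qquad g(a)=\beta a+O(\log W).$$

The proof is in Appendix A. We next show that the slope is the same for all types. Let
$$T=\lfloor W/30\rfloor,\qquad \alpha=h_{(1,1)}(T)/T .$$

**Theorem 2.7.** *We have $\frac14\le\alpha\le4$. For every type $\pi$ and all $N_0\le a\le W/25$,*
$$h_\pi(a)=\alpha a+O(\log W),\qquad g_\pi(a)=a/\alpha+O(\log W).$$

*Proof.* Let $\alpha_\pi,\beta_\pi$ be the slopes given by Lemma 2.6. Let $E_0=O(\log W)$ be an integer, at least 9, that bounds the errors for all types. By (1), all the slopes lie in $[3\eta,\,3.5]$.

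Take the window that starts at $N=\lfloor W/50\rfloor$, and let $q=\lfloor\eta N/5\rfloor=\Theta(W)$. Both of the following lengths $p$ fit in the window.

- For $p=\lceil\beta_\pi q\rceil+3E_0$ we have $\delta_g\le p-9$. So (2) gives $\alpha_\pi p+2E_0>q-9$.
- For $p=\lfloor\beta_\pi q\rfloor-3E_0$ we have $\delta_g\ge p+9$. So (3) gives $\alpha_\pi p-2E_0<q+9$.

Hence
$$\alpha_\pi\beta_\pi=1+O(\log W/W). \tag{4}$$

Let $b\in[W/100,\,W/25]$ and $a=\lfloor b/(1+\beta_\pi)\rfloor$. By (4), the point $P_\pi(a,a)$ is within some $E_1=O(\log W)$ of $(b,\alpha_\pi b)$ in each coordinate.

Given types $\pi$ and $\pi'$, use $b=W/50$ for $\pi$ and $b'=b+2E_1+9$ for $\pi'$. Lemma 2.5 gives
$$\alpha_{\pi'}b'+E_1>\alpha_\pi b-E_1-9.$$
Thus $\alpha_\pi-\alpha_{\pi'}\le O(\log W/W)$, and the same holds with the types exchanged.

Finally, $\alpha=\alpha_{(1,1)}+O(\log W/W)$. Together with (4) and the bounds on the slopes, this proves the theorem. ∎

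Exchanging the bidders exchanges $h$ and $g$, so the conclusion of Theorem 2.7 then holds with $1/\alpha$ in place of $\alpha$. **We assume from now on that it holds with $1\le\alpha\le4$.**

### 2.4 Shattering the Quantities

Bob can give Alice any nondecreasing menu within a fixed band, up to a logarithmic error.

**Theorem 2.8.** *There is an integer $E=O(\log W)$, depending only on $\rho$ and $W$, with the following property. Let $\tau_1\le\dots\le\tau_{m-1}$ be integers in $[T,(1+\eta/5)T]$. Let $D=\lfloor(1+\alpha)T\rfloor$, and define Bob's valuation by*
$$u(0)=0,\qquad u(m-s)=D-\lfloor\alpha\tau_s\rfloor\quad(1\le s\le m-1),\qquad u(m)=D .$$
*Then $|p_u(s)-\tau_s|\le E$ for all $1\le s\le m-1$.*

*Proof.* The function $u$ is nondecreasing and $2T\le D\le W/6$. For $1\le t\le m-1$,
$$(1-0.8\eta)T-1\le u(t)\le T+1.$$

Fix $s$, and give Alice the valuation $[s;a,0]$, where $a=\tau_s\pm E$ and $E=O(\log W)$ is chosen below. For large $W$, the number $a$ is close to both $u(t)$ and $u(t)+1$, for every $1\le t\le m-1$. Moreover, $a$ and $u(t)$ are both less than $(1+4\eta)T<D/\rho$.

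Since $\mathrm{OPT}\ge D$, either Bob gets all the items or both bidders get positive value.

*Case 1: Bob gets all the items.* Let him switch to $[m-s;\,u(m-s),\,x]$ with $x=\lfloor\alpha\tau_s\rfloor+1$. His gain is $1$ at $m$ and at most $0$ elsewhere, so he keeps all the items. The new profile has type $(s,m-s)$ and outcome $\mathsf B$. Lemma 2.3 and Theorem 2.7 give
$$\alpha\tau_s+1\ge x\ge h_{(s,m-s)}(a-1)-1\ge\alpha a-O(\log W).$$

*Case 2: Alice gets at least $s$ items, and Bob gets $t$ items with $1\le t\le m-s$.* Let Bob switch to $[t;\,u(t)+1,\,x]$ with $x=D-u(t)-1$. His gain is $1$ at $t$, at most $0$ below $t$, and $0$ at $m$. So his quantity stays in $\{t,\dots,m-1\}$. The new profile has type $(s,t)$, and its outcome is $\mathsf S$ by Lemma 2.1. Since $u(t)\le u(m-s)$, Lemma 2.3 and Theorem 2.7 give
$$\alpha\tau_s-2\le x\le h_{(s,t)}(a+1)+2\le\alpha a+O(\log W).$$

The two error terms do not depend on $E$. Choose $E$ larger than both by at least 3. Since $\alpha\ge1$, Case 1 is impossible for $a=\tau_s+E$. So Alice gets at least $s$ items, and taxation gives $p_u(s)\le\tau_s+E$. Likewise, Case 2 is impossible for $a=\tau_s-E$. So Alice gets nothing, and taxation gives $p_u(s)\ge\tau_s-E$. ∎

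*Proof of Theorem 1.3.* Let $\Delta=2E+2$ and $y_0=\lceil T/\Delta\rceil$. For $1\le s\le r$, let
$$Y_s=\{y_0+(s-1)k+j:\ 0\le j<k\}.$$
Given any choice of $y_s\in Y_s$, put $\tau_s=\Delta y_s+\Delta/2$ for $s\le r$, and $\tau_s=\tau_r$ for $s>r$.

This sequence is nondecreasing and lies in $[T,\,T+2\Delta rk]$. If $C$ is large enough, then $2\Delta rk\le\eta T/5$. Theorem 2.8 then provides a valuation $u$ with $|p_u(s)-\tau_s|<\Delta/2$ for all $s$. Its rounded menu equals $y_s$ at each $s\le r$. ∎

## 3 Inapproximability in the Communication Model

**Step I: Shattering many quantities.** This is Theorem 1.3, and it is the only step that uses the approximation ratio.

**Step II: Embedding a hard problem.** Let $\mathrm{EXCEED}_{r,k}$ be the following problem. Alice holds $\xi\in\{1,\dots,k\}^r$, Bob holds $\zeta\in\{1,\dots,k\}^r$, and they must decide whether $\xi_s>\zeta_s$ for some $s$.

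**Lemma 3.1.** *Consider any truthful mechanism for which some $\mathcal H_\Delta$ $2k$-shatters a set of $r$ quantities. Then a protocol for its allocation rule solves $\mathrm{EXCEED}_{r,k}$ with one extra bit.*

*Proof.* Let $R$ be the shattered set, with witnesses $Y_s=\{y_{s,1}<\dots<y_{s,2k}\}$. Index $\xi$ and $\zeta$ by $R$. Bob chooses a valuation $u$ whose rounded menu equals $y_{s,2\zeta_s}$ at every $s\in R$. Alice sets $w_s=\Delta\, y_{s,2\xi_s-1}\le W$ and
$$v(q)=\max\big(\{0\}\cup\{w_s: s\in R,\ s\le q\}\big).$$
If $\xi_s\le\zeta_s$, then $w_s<\Delta\, y_{s,2\zeta_s}\le p_u(s)$. If $\xi_s>\zeta_s$, then $w_s\ge\Delta(y_{s,2\zeta_s}+1)>\min(p_u(s),W)$, and hence $w_s>p_u(s)$.

Suppose that $\xi_s>\zeta_s$ for some $s$. Then the maximum of $v-p_u$ is positive, so by taxation Alice receives positive value.

Suppose that there is no such $s$. Any quantity $q$ of positive value has $v(q)=w_s<p_u(s)\le p_u(q)$ for some $s\le q$. By taxation, Alice does not receive such a quantity.

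So the players run the protocol on $(v,u)$, and Alice announces whether her value is positive. ∎

*Proof of Theorem 1.4.* Let $C_0$ be the constant of Theorem 1.3, and take $C=4C_0$.

1. Let $r=m-1$ and $k=\lceil W/(Cm\log W)\rceil$. If $k=1$, the claim is vacuous. Otherwise $2kr\le W/(C_0\log W)$, so Theorem 1.3 and Lemma 3.1 apply.

   Each of the $k^r$ inputs $(\xi,\xi)$ of $\mathrm{EXCEED}_{r,k}$ has answer "no". If $\xi\ne\xi'$, then $(\xi,\xi')$ or $(\xi',\xi)$ has answer "yes". These inputs therefore form a fooling set, and at least $r\log k$ bits are needed. Subtracting the extra bit gives the claim.

2. Let $k=2$ and $r=\min\{m-1,\lfloor W/(C\log W)\rfloor\}$. The problem $\mathrm{EXCEED}_{r,2}$ asks whether $\{s:\xi_s=2\}$ intersects $\{s:\zeta_s=1\}$. This is set disjointness on $r$ elements, whose bounded-error randomized communication complexity is $\Omega(r)$ [11].

3. Restrict the mechanism to integer values at most $m^2$. It remains truthful and keeps its ratio. Each value query can be simulated with $O(\log m)$ bits, while item 1 requires $\Omega(m\log m)$ bits. ∎

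## 4 Inapproximability in the Computational Model

The valuations in Theorem 2.8 are given by an explicit formula. We can therefore embed satisfiability in the shattered quantities by a uniform reduction.

*Proof of Theorem 1.5.* Suppose that such a mechanism exists. Let $\varphi$ be a formula in $\ell$ variables, where $\ell$ is large. Put $m=2^\ell+1$ and $W=m^2$, and identify the assignments with $1,\dots,m-1$.

The mechanism's output might depend on the circuit that encodes a valuation. We therefore fix one circuit for each valuation. For two-step valuations we take canonical circuits of size $\mathrm{poly}(\ell)$, and for the two valuations below we take the circuits built by the reduction. The mechanism is then a truthful mechanism on valuations, and Section 2 applies to it.

First compute $h_{(1,1)}(T)$ by binary search, using $O(\ell)$ calls to the mechanism. This gives the rational number $\alpha$. If $\alpha<1$, exchange the bidders and replace $\alpha$ by $1/\alpha$. The number $E$ of Theorem 2.8 can be taken to be a fixed multiple of $\ell$.

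Let $\tau_s=T+4Es$. Since $Em=o(T)$, Theorem 2.8 applies to this sequence. Let $u$ be the valuation it specifies. Define Alice's valuation by $v(0)=0$, $v(m)=v(m-1)$, and
$$v(s)=\begin{cases}\tau_s+2E&\text{if $s$ satisfies $\varphi$,}\\ \tau_s-2E&\text{otherwise,}\end{cases}\qquad 1\le s\le m-1 .$$
Both valuations are nondecreasing, and circuits for them can be built in polynomial time.

If some $s$ satisfies $\varphi$, then $v(s)>p_u(s)$, so Alice gets at least one item. If none does, then $v(s)<p_u(s)$ for $1\le s\le m-1$. The same holds for $s=m$, because $p_u(m)\ge p_u(m-1)$. So Alice gets nothing. One further call to the mechanism thus decides whether $\varphi$ is satisfiable. ∎

## References

[1] S. Bikhchandani, S. Chatterji, R. Lavi, A. Mu'alem, N. Nisan and A. Sen. Weak monotonicity characterizes deterministic dominant-strategy implementation. *Econometrica* 74, 2006.

[2] P. Briest, P. Krysta and B. Vöcking. Approximation techniques for utilitarian mechanism design. *STOC* 2005.

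[3] A. Daniely, M. Schapira and G. Shahaf. Inapproximability of truthful mechanisms via generalizations of the VC dimension. arXiv, 2014; *STOC* 2015.

[4] S. Dobzinski. An impossibility result for truthful combinatorial auctions with submodular valuations. *STOC* 2011.

[5] S. Dobzinski. Computational efficiency requires simple taxation. *FOCS* 2016.

[6] S. Dobzinski and S. Dughmi. On the power of randomization in algorithmic mechanism design. *FOCS* 2009.

[7] S. Dobzinski and N. Nisan. Mechanisms for multi-unit auctions. *EC* 2007; *Journal of Artificial Intelligence Research* 37, 2010.

[8] S. Dobzinski and N. Nisan. Multi-unit auctions: beyond Roberts. *EC* 2011; *Journal of Economic Theory* 156, 2015.

[9] S. Dobzinski, S. Ron and J. Vondrák. On the hardness of dominant strategy mechanism design. *STOC* 2022.

[10] D. H. Hyers. On the stability of the linear functional equation. *Proceedings of the National Academy of Sciences* 27, 1941.

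[11] B. Kalyanasundaram and G. Schnitger. The probabilistic communication complexity of set intersection. *SIAM Journal on Discrete Mathematics* 5, 1992.

[12] R. Lavi, A. Mu'alem and N. Nisan. Towards a characterization of truthful combinatorial auctions. *FOCS* 2003.

[13] N. Nisan. Algorithmic mechanism design through the lens of multi-unit auctions. Survey, 2014.

[14] N. Nisan and I. Segal. The communication requirements of efficient allocations and supporting prices. *Journal of Economic Theory* 129, 2006.

[15] C. Papadimitriou, M. Schapira and Y. Singer. On the hardness of being truthful. *FOCS* 2008.

[16] F. V. Qiu. The hardness of dominant strategy mechanism design, revisited. arXiv:2610.06773, 2026.

[17] K. Roberts. The characterization of implementable choice rules. In *Aggregation and Revelation of Preferences*, North-Holland, 1979.

[18] B. Vöcking. A universally-truthful approximation scheme for multi-unit auctions. *SODA* 2012.

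# Appendix

## A Proof of Lemma 2.6

The hypotheses are symmetric in $h$ and $g$, so we treat only $h$. A *$p$-increment* of $h$ is a difference $h(a+p)-h(a)$. In the first two claims, all increments are taken inside one window, which starts at $N$ and has length $L=\lfloor\eta N\rfloor$.

**Claim 1.** *Every 1-increment of $h$ is less than $\Lambda=\lceil144/\eta\rceil+18$.*

*Proof.* Let $q=\Lambda-9$, which is at most $L$ by the choice of $N_0$. Suppose that some 1-increment of $h$ is at least $q+9$. By (3) with $p=1$, every $q$-increment of $g$ is at most 9. By (2) with $p=18$, every 18-increment of $h$ then exceeds $q-9\ge144/\eta$.

The window contains $\lfloor L/18\rfloor\ge\eta N/36$ consecutive intervals of length 18. So $h$ increases by more than $4N$ within the window. This is impossible, since $0\le h\le3(1+\eta)N<4N$ there. ∎

**Claim 2.** *If $p\ge18$ and $\Lambda p+9\le L$, then any two $p$-increments of $h$ differ by at most $18\Lambda+18$.*

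*Proof.* Let $\delta$ be a $p$-increment of $h$. By (2) with $q=0$ we have $\delta>-9$, and by Claim 1 we have $\delta\le\Lambda p$. So $q=\delta+9$ lies between $1$ and $L$.

Since $\delta\le q-9$, condition (2) shows that every $q$-increment of $g$ exceeds $p-9=(p-18)+9$. Now apply (3) with $p-18$ in place of $p$. It shows that every $(p-18)$-increment of $h$ is less than $q+9=\delta+18$. By Claim 1, every $p$-increment of $h$ is less than $\delta+18+18\Lambda$. ∎

Let $K=\max\{N_0,\lceil4\Lambda/\eta\rceil\}$.

**Claim 3.** *If $p\ge32$ and $5Kp\le W/10$, then any two $p$-increments of $h$ inside $[Kp,4Kp]$ differ by $O(1)$.*

*Proof.* Consider the windows that start at the points $Kp+i\lfloor\eta Kp/2\rfloor\le4Kp$, for $i\ge0$. There are $O(1)$ of them, and Claim 2 applies to each. Every interval of length $p$ in $[Kp,4Kp]$ lies in one of them. Any two consecutive windows share an interval of length $p$. Chaining Claim 2 along the windows proves the claim. ∎

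Let $J$ be the largest integer with $5K2^J\le W/10$. Then $4K2^J>W/25$. For $5\le j\le J$, put
$$\sigma_j=2^{-j}\big(h(K2^j+2^j)-h(K2^j)\big),$$
and let $\alpha=\sigma_J$. Note that $|\alpha|\le3(K+1)$.

For $j<J$, the increment that defines $\sigma_{j+1}$ is the sum of two $2^j$-increments inside $[K2^j,4K2^j]$. By Claim 3, $\sigma_{j+1}=\sigma_j+O(2^{-j})$. Summing the geometric series gives $\sigma_j=\alpha+O(2^{-j})$. By Claim 3 again,
$$\text{every $2^j$-increment of $h$ inside $[K2^j,4K2^j]$ equals }\alpha2^j+O(1). \tag{5}$$

Now let $N_0\le a\le W/25$, and start at $b=a$. While $b\ge64K$, choose $j\in\{5,\dots,J\}$ with $2K2^j\le b\le4K2^j$, and replace $b$ by $b-2^j$.

By (5), each step changes $h(b)-\alpha b$ by $O(1)$. Each step multiplies $b$ by at most $1-1/(4K)$, so there are $O(\log W)$ steps. At the end $N_0\le b<64K$, and hence $|h(b)-\alpha b|=O(1)$. Therefore $h(a)=\alpha a+O(\log W)$. ∎

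## B Background: Truthful Mechanisms

A mechanism maps the reported valuations to an allocation and a real payment for each bidder. It is *truthful* if, whatever the others report, a bidder maximizes value minus payment by reporting the true valuation. We assume nothing else about the payments.

**Weak monotonicity.** Fix the other reports. Suppose that a bidder gets $q$ items and pays $y$ when reporting $v$, and gets $q'$ items and pays $y'$ when reporting $v'$. Truthfulness gives
$$v(q)-y\ge v(q')-y'\qquad\text{and}\qquad v'(q')-y'\ge v'(q)-y.$$
Adding these yields $v'(q')-v(q')\ge v'(q)-v(q)$.

**Taxation.** The domain is finite, so the minima in Definition 1.2 exist, and $\bar p_u$ is clearly nondecreasing. Suppose that Alice, reporting $v$, gets $q^*$ items and pays $y$. Then $y\ge\bar p_u(q^*)$. For any $q$ with $\bar p_u(q)<\infty$, some report wins her at least $q$ items at payment $\bar p_u(q)$. Since $v$ is nondecreasing, truthfulness gives
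$$v(q^*)-\bar p_u(q^*)\ge v(q^*)-y\ge v(q)-\bar p_u(q).$$
Adding $\bar p_u(0)$ throughout shows that $q^*$ maximizes $v-p_u$.

## C Open Questions

**Small values.** For $W\le m$, Theorem 1.4 gives $\Omega(W/\log W)$ bits, while full revelation takes $O(W\log(2m/W))$ bits. Part of this gap comes from the error in Theorem 2.7. Can that error be reduced to $O(1)$?

**A complete characterization.** We determine the behavior of a mechanism only on the profiles needed for shattering. What are all the truthful two-bidder mechanisms with ratio below 2? The scalable ones for two items are the triage auctions of [8].

**Several kinds of goods.** Our argument rests on a region of valuations in which each bidder's quantity determines the outcome. Are there such regions for ratios above 2 when there are several distinct goods, each in large supply?
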